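\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\F}{\mathbf F}
\newcommand{\I}{\mathbb I}\newcommand{\f}{\boldsymbol f}\newcommand{\m}{\mathfrak m}
\newcommand{\cN}{\mathcal N}\newcommand{\cC}{\mathcal C}\newcommand{\cL}{\mathcal L}
\newcommand{\fil}{\mathscr F}\newcommand{\rb}{\bar\rho}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Fitt}{Fitt}
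\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}

\begin{document}
\title[Greenberg's conjecture for almost all levels]
{Derivatives of $p$-adic $L$-functions and Greenberg's nonvanishing conjecture for almost all levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an ordinary modular mod $p$ Galois representation, subject to mild hypotheses, and raise its level at admissible primes. We show that for a set of levels of density one, every Hida family lifting it satisfies Greenberg's nonvanishing conjecture. For root number $-1$ this says that almost all $p$-adic $L$-functions in the family have a simple zero at the center. The minimality of the generic Selmer rank and the non-degeneracy of the cyclotomic height are obtained as conclusions.
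\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p\geqslant7$ be a prime, and let $\f\in\I[[q]]$ be a Hida family with trivial tame character, where $\I$ is a normal domain finite over the weight algebra. We write $\f_k$ for any specialization of $\f$ with trivial nebentypus and weight $k\equiv2\pmod{2(p-1)}$. The $p$-adic $L$-functions $L_p(\f_k,s)$ of \cite{MTT} have a functional equation with center $k/2$. Its sign $(-1)^e$, where $e\in\{0,1\}$, depends only on $\f$. The following conjecture originates in \cite{Gr}; we take its formulation from \cite{CW}.

\begin{conj}[\bf Greenberg's nonvanishing conjecture]
With finitely many exceptions,
\[
\ord_{s=k/2}L_p(\f_k,s)=e.
\]
\end{conj}

When $e=1$ the conjecture contains a generic form of Schneider's conjecture on $p$-adic heights. For CM families the nonvanishing of these heights is accessible, by the work of Agboola--Howard and Rubin \cite{AH} and of Burungale--Disegni \cite{BuD}. For non-CM families, Castella and Wan \cite[Thm.~B]{CW} deduced the case $e=1$ from two assumptions: that the Selmer group of the self-dual twist $T_{\f}^\dagger$ of Hida's Galois representation has $\I$-rank one, and that the $\I$-adic cyclotomic height is non-degenerate. For complex $L$-functions, there are results that propagate nonvanishing from one specialization to others \cite{Ho2,Vi}, and verifications for particular families \cite{PS}.

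Here we dispense with both assumptions of Castella--Wan for almost all levels in a residual class. Let $N$ be squarefree and prime to $p$, let $g\in S_2(\Gamma_0(N))$ be a $p$-ordinary newform, and let $\rb:G_\Q\to\GL_2(\F)$ be its residual representation, with $\F$ finite. We assume throughout that:
\begin{itemize}
\item[(h1)] the image of $\rb$ contains $\SL_2(\F)$,
\item[(h2)] $\rb$ is ramified at each prime factor of $N$,
\item[(h3)] $a_p(g)\neq\pm1$ in $\F$.
\end{itemize}
If $g$ belongs to a semistable elliptic curve, these conditions hold for a set of primes $p$ of density one. As in \cite{BD}, call a prime $\ell\nmid Np$ \emph{admissible} if
\[
\ell\not\equiv\pm1\pmod p\qquad\text{and}\qquad
\tr\rb(\Frob_\ell)=\varepsilon_\ell(\ell+1)\quad\text{with }\varepsilon_\ell\in\{\pm1\}.
\]
Let $\cN$ be the set of squarefree products of admissible primes. For $n\in\cN$, let $\mathcal H(n)$ be the set of Hida families of tame level $Nn$, trivial tame character and residual representation $\rb$. It is nonempty by \cite{DT}. The root number of its members is that of $g$ times $\prod_{\ell\mid n}(-\varepsilon_\ell)$, so both signs occur.

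We also fix a Dirichlet character $\eta$ with $\eta^2=1$ and conductor $c_\eta$ prime to $Np$. The main case is $\eta=1$.

\begin{ThmA}
There is a subset $\cN_\eta\subset\cN$ with
\[
\lim_{x\to\infty}\frac{\#\{n\in\cN_\eta:n\leqslant x\}}{\#\{n\in\cN:n\leqslant x\}}=1
\]
and the following property. For every $n\in\cN_\eta$ and every $\f\in\mathcal H(n)$, we have
\[
\ord_{s=k/2}L_p(\f_k\otimes\eta,s)=e
\]
for all but finitely many $\f_k$, where $e\in\{0,1\}$ and $(-1)^e$ is the root number of $\f\otimes\eta$.
\end{ThmA}

The two assumptions of Castella--Wan are themselves true at these levels.

\begin{ThmB}
Let $n\in\cN_\eta$ and $\f\in\mathcal H(n)$. Then the Greenberg Selmer group $\Sel_{\tt Gr}(\Q,T_{\f}^\dagger\otimes\eta)$ has $\I$-rank $e$, and its cyclotomic height pairing is non-degenerate. For all but finitely many $\f_k$, the central Bloch--Kato Selmer group of $\f_k\otimes\eta$ has dimension $e$ and non-degenerate $p$-adic height.
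\end{ThmB}

\begin{rem}
Let $\mathcal K$ be an imaginary quadratic field of discriminant prime to $Np$, with character $\epsilon_{\mathcal K}$. The Selmer group over $\mathcal K$ is the orthogonal sum of those for $\eta=1$ and $\eta=\epsilon_{\mathcal K}$. Hence the height pairing over $\mathcal K$ considered in \cite{CW} is non-degenerate for $n\in\cN_1\cap\cN_{\epsilon_{\mathcal K}}$.
\end{rem}

\begin{rem}
Theorem~A falls short of the full conjecture. It gives no information about a family chosen in advance, such as the one through $g$, and it does not treat level raising at primes $\ell\equiv\pm1\pmod p$. On the other hand, it covers every family of each level in $\cN_\eta$, whatever the size of the residual Selmer group or the singularities of the Hecke algebra.
\end{rem}

Let us outline the proof. A family of level $Nm\ell$ meets the deformation space of level $Nm$ where its monodromy at $\ell$ vanishes; such crossings were studied in \cite{EPW,KM}. Suppose that $\varepsilon_\ell\eta(\ell)=1$. At a suitable crossing point, either the Selmer group of level $Nm\ell$ is zero, or the only central zero comes from the Euler factor at $\ell$. That zero is simple because $\log_p\ell\neq0$. This replaces the transcendence input usually needed for heights (\S\ref{sec:def}).

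To find suitable crossing points, we observe that the crossing locus for a random $\ell$ is a random hypersurface section of a two-dimensional local ring, in the spirit of \cite{Po}. We bound intersection multiplicities as the primes of $n$ are added one at a time (\S\ref{sec:random}). The multiplicities may grow, but they return to a bounded value whenever a residual Selmer group vanishes, and the returns are frequent enough to outweigh the growth (\S\ref{sec:main}).

The effect of one auxiliary prime on Selmer groups is familiar from \cite{Ra,BD,Ho1,Zh}. The Markov chain viewpoint is that of \cite{KMR}, and the division of the integers into boxes follows \cite{Sm}. To avoid GRH we prove in \S\ref{sec:cheb} a Chebotarev theorem for almost all levels, of the kind found in \cite{PTW,TZ,LS}, in which the degree is allowed to grow.

\section{Deformation rings and Selmer groups}\label{sec:def}

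We write $\chi$ for the $p$-adic cyclotomic character and $\ad^0$ for the trace zero adjoint of $\rb$. The maximal ideal of a local ring is denoted by $\m$, and base change by a subscript.

\subsection{Ordinary deformation rings}

Put $\varepsilon_v=a_v(g)$ for $v\mid N$, and identify each sign $\varepsilon_v$ with an unramified character of $G_{\Q_v}$. For $n\in\cN$, let $R(n)$ be the universal ring over $W(\F)$ for deformations $\rho$ of $\rb$ with determinant $\chi$, unramified outside $pNn$, such that:
\begin{itemize}
\item $G_{\Q_p}$ stabilizes a line lifting the line of $\rb$ on which inertia acts by $\chi$,
\item $\rho|_{G_{\Q_v}}\simeq\varepsilon_v\otimes\left(\begin{smallmatrix}\chi&*\\0&1\end{smallmatrix}\right)$ for all $v\mid Nn$.
\end{itemize}
For $\f\in\mathcal H(n)$, the representation $T_{\f}^\dagger$ defines a map $R(n)\to\I$. This map is finite, since the action of inertia at $p$ on the ordinary line recovers the weight variable.

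For $\ell\mid n$, a generator of tame inertia acts by $\left(\begin{smallmatrix}1&\nu_\ell\\0&1\end{smallmatrix}\right)$, where $\nu_\ell\in\m$ is defined up to a unit. For admissible $\ell\nmid n$, put
\[
y_\ell=\tr\rho(\Frob_\ell)-\varepsilon_\ell(\ell+1)\in\m.
\]

\begin{lem}\label{lem:ring}
\begin{enumerate}
\item[(i)] If $\ell\nmid n$ is admissible, then $R(n\ell)/(\nu_\ell)=R(n)/(y_\ell)$.
\item[(ii)] If $R(n)/(F,z)$ has finite length for some $F,z\in\m$, then $R(n)$ is Cohen--Macaulay of dimension two.
\end{enumerate}
\end{lem}

\begin{proof}
Both rings in (i) classify the deformations of level $n$ for which $\Frob_\ell$ has eigenvalues $\varepsilon_\ell\ell$ and $\varepsilon_\ell$.

For (ii), we check that the local conditions are liftable. At $v\mid Nn$, deformations to $A$ are given by Kummer classes in $H^1(\Q_v,A(1))$. These lift, and the tangent space has dimension $h^0(\Q_v,\ad^0)$. At $p$, let $\mathfrak b\subset\ad^0$ be the stabilizer of the ordinary line. Then $H^2(\Q_p,\mathfrak b)=0$ by (h3), and the tangent space $H^1(\Q_p,\mathfrak b)$ has dimension $h^0(\Q_p,\ad^0)+2$.

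Since $\rb$ is odd, the Greenberg--Wiles formula shows that if the global tangent space has dimension $t$, then the dual Selmer group has dimension $t-1$. Thus $R(n)$ is a quotient of $W(\F)[[x_1,\dots,x_t]]$ by at most $t-1$ relations \cite{Bo}. Under the hypothesis of (ii) it has dimension at most two, so it is a complete intersection of dimension two.
\end{proof}

\begin{lem}\label{lem:image}
For every Artinian quotient $A$ of $R(n)$, we have $\rho_A(G_{\Q^{\rm ab}})=\SL_2(A)$.
\end{lem}

\begin{proof}
We use induction on the length. The case $A=\F$ follows from (h1), as $\SL_2(\F)$ is perfect. Let $J$ be a minimal ideal of $A$ and $H=\rho_A(G_{\Q^{\rm ab}})$. The module $\ad^0$ is irreducible over $\F_p[\SL_2(\F)]$. So if $H\neq\SL_2(A)$, then $H$ maps isomorphically onto $\SL_2(A/J)$.

Since $|\F|\geqslant7$, the tautological representation of $\SL_2(A/J)$ is the universal deformation of its reduction \cite[Thm.~1]{Do}. Hence after conjugation $H=\SL_2(A')$ for a proper $W(\F)$-subalgebra $A'\subset A$. The image of $\rho_A$ normalizes the additive span ${\rm M}_2(A')$ of $H$, so it lies in $(1+\m)\GL_2(A')$. As $p$ is odd and $\det\rho_A$ takes values in $A'$, the image lies in $\GL_2(A')$. This contradicts the surjectivity of $R(n)\to A$.
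\end{proof}

\subsection{Selmer groups}

Let $T=\rho\otimes\eta$, with $\rho$ universal over $R(n)$, and let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $pNnc_\eta\infty$. For $v\mid pNn$, let $\fil_v^-T$ be the quotient of $T$ by the stable line specified above. For an $R(n)$-module $M$ of finite length, set
\[
\Sel_n(M)=\ker\Bigl\{H^1(G_S,T\otimes M)\to\bigoplus_{v\mid pNn}H^1(\Q_v,\fil_v^-T\otimes M)\Bigr\}.
\]
Each cohomology group here is left exact in $M$. Indeed, in each case either the residual representation has no invariants (at $p$, by (h3)), or the action is trivial. Pontryagin duality therefore gives a finitely generated $R(n)$-module $X(n)$ with
\[
\Sel_n(M)=\Hom_{R(n)}(X(n),M).
\]
Passing to the limit, the same holds when $M$ is a $p$-adic field over $R(n)$.

Call an admissible prime $\ell$ \emph{split} if $\varepsilon_\ell\eta(\ell)=1$. Let $\ell\nmid n$ be split, and let $M$ be a module over $A=R(n)/(y_\ell)$. Then
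\[
H^1(\Q_\ell,T\otimes M)=H^1(\Q_\ell,M(1))\oplus H^1(\Q_\ell,M)\simeq M\oplus M,
\]
and the second summand is the unramified part. Denote the two components by $\partial$ and $u$. Inside the Selmer group with no condition at $\ell$, we have
\begin{equation}\label{eq:kernels}
\Sel_n(M)=\ker\partial,\qquad\Sel_{n\ell}(M)=\ker u.
\end{equation}
On $\Sel_n(M)$, the map $u$ is evaluation at an element $\xi_\ell\in X(n)_A$, defined up to a unit.

\begin{lem}\label{lem:sel}
Let $\ell\nmid n$ be admissible, and put $A=R(n)/(y_\ell)$.
\begin{enumerate}
\item[(i)] If $\ell$ is not split, then $X(n\ell)_A=X(n)_A$.
\item[(ii)] If $\ell$ is split, then $X(n)_A/(\xi_\ell)$ is the quotient of $X(n\ell)_A$ by a cyclic submodule. In particular, $\Fitt_0(X(n)_A/(\xi_\ell))\subset\Fitt_1(X(n\ell)_A)$.
\item[(iii)] Let $\ell$ be split and let $A\to E$ be a continuous map to $\F$ or to a $p$-adic field. If $\xi_\ell\neq0$ in $X(n)_E$, then $X(n\ell)_E=X(n)_E/(\xi_\ell)$.
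\end{enumerate}
\end{lem}

\begin{proof}
In (i), the local cohomology at $\ell$ is zero. Part (ii) follows from \eqref{eq:kernels}, since $X(n)_A/(\xi_\ell)$ represents $\ker\partial\cap\ker u$. For (iii), choose $z\in\Sel_n(E)$ with $u(z)\neq0$. The local conditions are isotropic, because they come from lines in the symplectic representation $T$. Global reciprocity thus gives $\partial(c)u(z)=0$ for every $c\in\Sel_{n\ell}(E)$, so $\partial(c)=0$.
\end{proof}

\subsection{A criterion for simple zeros}

We shall use the main conjecture in the following form \cite[Thm.~1]{SU}, which includes Kato's divisibility. Let $h$ be an ordinary newform of trivial character, weight $k\equiv2\pmod{p-1}$ and level prime to $p$. Suppose that its residual representation is irreducible, and ramified at a prime exactly dividing the level. Then its dual Selmer group over the cyclotomic $\Z_p$-extension is torsion, with characteristic ideal generated by the $p$-adic $L$-function after inverting $p$. Since $N>1$, this applies to the newforms attached to $\f_k\otimes\eta$ for $k>2$.

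\begin{prop}\label{prop:crit}
Let $n=m\ell\in\cN$ with $\ell$ a split prime, and put $A=R(m)/(y_\ell)$. Assume that:
\begin{itemize}
\item[(a)] $A/(p)$ has finite length, and so does $A/(\nu_q)$ for each prime $q\mid m$,
\item[(b)] $X(m)_A/(\xi_\ell)$ has finite length.
\end{itemize}
Then the conclusions of Theorems~A and~B hold for every $\f\in\mathcal H(n)$.
\end{prop}

\begin{proof}
For a continuous map from $\I$ to a $p$-adic field $E$, put $V=T_E$. Let $\widetilde V=V\otimes E[t]/(t^2)$, with the action twisted by $1+t\log_p\chi$. For $U\in\{V,\widetilde V\}$, put
\[
S(U)=\ker\{H^1(G_S,U)\to H^1(\Q_p,\fil_p^-U)\}.
\]
As before, $S(\widetilde V)$ is dual to the fibre of a finitely generated $\I$-module, so its dimension is upper semicontinuous. If $v\mid Nn$ and the monodromy of $V$ at $v$ is nonzero, then $H^0(\Q_v,V)=0$. By self-duality and the Euler characteristic formula, we then have
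\begin{equation}\label{eq:acyclic}
H^*(\Q_v,V)=0.
\end{equation}
This applies to every $v\mid Nn$ at the points $\f_k$. We claim that
\begin{equation}\label{eq:claim}
\dim_ES(\widetilde V)\leqslant1\qquad\text{at all but finitely many }\f_k.
\end{equation}

Choose a height one prime $\mathfrak q\subset\I$ containing $\nu_\ell$. Then $\I/\mathfrak q$ is a one-dimensional domain, finite over $A$. By (a), the elements $p$ and $\nu_q$ for $q\mid m$ are nonzero in it. Let $E$ be its fraction field. By (b), the space $X(m)_E$ is spanned by $\xi_\ell$.

If $\xi_\ell\neq0$ in $X(m)_E$, then $X(n)_E=0$ by Lemma~\ref{lem:sel}(iii), so $X(n)_\I$ is torsion. By \eqref{eq:acyclic}, at almost all $\f_k$ we get $S(V)=0$, and therefore $S(\widetilde V)=0$.

Otherwise $X(m)_E=0$. At $\mathfrak q$, the vanishing \eqref{eq:acyclic} holds for all $v\mid Nm$. Hence $S(V)$ has no nonzero class unramified at $\ell$. By left exactness the same is true of $S(\widetilde V)$, which thus injects into
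\[
H^1(I_\ell,\widetilde V)^{\Frob_\ell=1}=\widetilde V(-1)^{\Frob_\ell=1}.
\]
Here Frobenius acts by $(1+t\log_p\ell)\,{\rm diag}(1,\ell^{-1})$. Since $\log_p\ell\neq0$, the fixed space has dimension one. Semicontinuity now proves \eqref{eq:claim}.

Take $\f_k$ as in \eqref{eq:claim} with $k>2$. Complete the dual cyclotomic Selmer group of $\f_k\otimes\eta$ at the central point, and write the result as $\bigoplus_iE[[t]]/(t^{e_i})$ with $e_i\geqslant1$. By (h3) and \eqref{eq:acyclic} the control theorem has no error terms there, so
\[
\dim S(V)=\sum_i1,\qquad\dim S(\widetilde V)=\sum_i\min(e_i,2).
\]
Therefore $\sum e_i\leqslant1$. By the main conjecture, $\sum e_i$ is the order of $L_p(\f_k\otimes\eta,s)$ at $k/2$. The functional equation forces this order to be $e$, and then $\dim S(V)=\dim S(\widetilde V)=e$.

Finally, $S(V)$ is the Bloch--Kato Selmer group. Its height pairing is obtained from the connecting map of $0\to V\to\widetilde V\to V\to0$ and global duality \cite[\S11.1]{Ne}. The kernel of the pairing is thus the image of $S(\widetilde V)\to S(V)$, which has dimension $\dim S(\widetilde V)-\dim S(V)=0$. The statements over $\I$ follow by specialization.
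\end{proof}

\section{Distribution of admissible primes}\label{sec:cheb}

Let $K_0$ be the field cut out by $\rb\oplus\eta$. Apart from finitely many, the admissible primes are those whose Frobenius lies in a certain nonempty union of conjugacy classes $[\sigma]$ of $\Gal(K_0/\Q)$. Each such $\sigma$ has order dividing $p-1$. Let $\delta>0$ be the density of the admissible primes. Half of them are split, since $-1\in\SL_2(\F)$.

From now on $x$ is large, and implied constants depend only on $\rb$ and $\eta$. Put
\[
\cL=\log x,\qquad\lambda=\log\log x,\qquad D=\cL^{1/5000},\qquad Y_0=\exp(\cL^{1/50})=\exp(D^{100}).
\]
Cover $(Y_0,x]$ by $O(\cL^3)$ consecutive intervals $(Y,(1+\cL^{-2})Y]$. A \emph{cell} $\cC$ is the set of primes in one of these intervals with Frobenius in one of the classes $[\sigma]$. The Chebotarev theorem for $K_0$ gives $\#\cC\gg Y\cL^{-3}$.

\subsection{The Chebotarev theorem for almost all levels}

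\begin{prop}\label{prop:cheb}
There is a set $\mathcal E$ of positive integers, with $\sum_{d\in\mathcal E}1/d\ll\cL^{-2}$, for which the following holds. Let $m\leqslant x$ have no divisor in $\mathcal E$, and let $\cC$ be a cell of class $[\sigma]$ whose interval contains no prime factor of $m$. Let $L\supset K_0$ be Galois over $\Q$ and unramified outside $pNmc_\eta\infty$, with $[L:K_0]$ a power of $p$ and $[L:\Q]\leqslant D$. Then for every class function $\phi$ on $\Gal(L/\Q)$ with $|\phi|\leqslant1$,
\[
\frac1{\#\cC}\sum_{\ell\in\cC}\phi(\Frob_\ell)=\frac1{[L:K_0]}\sum_{\gamma\mapsto\sigma}\phi(\gamma)+O(\cL^{-1}).
\]
\end{prop}

\begin{proof}
Fix $\sigma$ and an interval $I=(Y,(1+\cL^{-2})Y]$, and put $K=K_0^\sigma$. Consider the irreducible characters $\psi$ of $G_K$ that factor through some $L$ as in the statement (with any ramification), but not through $K_0$. Let $d(\psi)$ be the product of the rational primes not dividing $pNc_\eta$ above which $\psi$ ramifies. Call $\psi$ \emph{bad} if the sum
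\[
s(\psi)=\sum_{{\rm N}\mathfrak p\in I}\psi(\Frob_{\mathfrak p}),
\]
taken over unramified primes of $K$, satisfies $|s(\psi)|>Y\cL^{-5}$. Let $\mathcal E$ consist of the numbers $d(\psi)\leqslant x$ with $\psi$ bad for some $\sigma$ and $I$.

The asserted formula follows from this definition. Restrict $\phi$ to the coset above $\sigma$, extend it by zero to $\Gal(L/K)$, and expand it in irreducible characters. The coefficients have total absolute value at most $D^{1/2}$, and the characters factoring through $K_0$ give the main term. Each $\ell\in\cC$ lies below the same number of degree one primes of $K$ with Frobenius $\sigma$, while primes of higher degree are negligible. It remains to bound $\mathcal E$.

\emph{Small conductors.} Suppose that $\log d(\psi)\leqslant D^{10}$. The extension $L'/K$ cut out by $\psi$ and $K_0$ has absolute degree at most $D$ and logarithmic discriminant $O(D^{11})$. By \cite[Thm.~1.3]{LO}, the Chebotarev theorem for $L'/K$ holds for $\log Y\gg D^{23}$ with error
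\[
O\bigl(Y^\beta+Y\exp(-c\sqrt{\log Y/D})\bigr),
\]
where $\beta$ is a possible simple real zero of $\zeta_{L'}$. By \cite[Thm.~3]{St}, such a zero comes from a subextension of $L'/K$ of degree at most two. This subextension lies in $K_0$ because $p$ is odd. So $\beta$ is bounded away from $1$, and $\psi$ is not bad.

\emph{Large conductors.} Let $\exp(D^{10})\leqslant Q\leqslant2x$. We show that fewer than $Q^{1/2}$ bad characters have $d(\psi)\leqslant Q$. Summing over dyadic $Q$, and over $\sigma$ and $I$, then completes the proof.

Suppose that $\psi_1,\dots,\psi_J$ are distinct such characters, with $J=\lceil Q^{1/2}\rceil$. Let $a_i$ be the completely multiplicative function on ideals of $K$ which equals $\psi_i(\Frob_{\mathfrak p})$ at unramified primes of norm greater than $D^4$, and is zero at all other primes. For $Z\geqslant3$, put
\[
B_{ij}=\sum_{\mathfrak a}a_i(\mathfrak a)\overline{a_j(\mathfrak a)}\,e^{-{\rm N}\mathfrak a/Z}.
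\]
As $\psi_i(1)^2\leqslant D$, Rankin's trick gives
\[
B_{ii}\ll Z\,\zeta_K(1+1/\log Z)^{2D}.
\]

Let $i\neq j$. The character $\psi_i\bar\psi_j$ factors through an extension of $\langle\sigma\rangle$ by a $p$-group. Since the order of $\sigma$ divides $p-1$, this group is supersolvable, hence monomial. Therefore $L(s,\psi_i\bar\psi_j)$ is a product of entire Hecke $L$-functions, of total degree $O(D)$ and total conductor at most $Q^{O(D^3)}$. The Dirichlet series of $a_i\bar a_j$ is this $L$-function times an Euler product which is holomorphic and bounded by $Q^{O(D^3)}$ on ${\rm Re}\,s\geqslant3/4$. Indeed, there are $O(\log Q)$ omitted primes, each contributing at most $2^D$, and the other factors are $1+O(D^2{\rm N}\mathfrak p^{-3/2})$. Mellin inversion and the convexity bound give
\[
|B_{ij}|\leqslant Z^{3/4}Q^{CD^3}
\]
for a constant $C$.

Take $Z=(2Y)^h$, with $h$ the least integer for which $Z^{1/4}\geqslant Q^{CD^3+1}$. Then $h\ll1+D^{-97}\log Q$, and $\sum_j|B_{ij}|\leqslant Z\cL^{O(D)}$. We can write
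\[
s(\psi_i)^h=\sum_{{\rm N}\mathfrak a\leqslant Z}c(\mathfrak a)a_i(\mathfrak a),
\qquad\sum c(\mathfrak a)^2\leqslant h!\,(C'Y)^h,
\]
with $c$ independent of $i$. Bombieri's form of Bessel's inequality \cite[Ch.~1]{Mo} yields
\[
J(Y\cL^{-5})^{2h}\leqslant\sum_i|s(\psi_i)|^{2h}
\ll\sum c(\mathfrak a)^2\cdot\max_i\sum_j|B_{ij}|
\leqslant h!\,(2C'Y^2)^h\cL^{O(D)}.
\]
Thus $\log J\ll(h+D)\log\cL=o(\log Q)$, a contradiction.
\end{proof}

We call $m\leqslant x$ \emph{regular} if it has no divisor in $\mathcal E$. We call $(m,\cC)$ a \emph{regular pair} if in addition $m\in\cN$ and the interval of $\cC$ contains no prime factor of $m$.

\subsection{The Haar model}

\begin{lem}\label{lem:haar}
Let $m\in\cN$, let $[\sigma]$ be an admissible class with sign $\varepsilon$, and choose $\gamma$ according to Haar measure in the coset of $G_S$ above $\sigma$. Put $y(\gamma)=\tr\rho(\gamma)-\varepsilon(1+\chi(\gamma))$ and $\theta=1/|\F|$.
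\begin{enumerate}
\item[(i)] The element $y(\gamma)$ is Haar distributed in $\m\subset R(m)$.
\item[(ii)] If $\sigma$ is split, there is an element $\xi(\gamma)\in X(m)$, equal to $\xi_\ell$ modulo $y_\ell$ when $\gamma=\Frob_\ell$, such that $(y(\gamma),\xi(\gamma))$ is Haar distributed in $\m\times X(m)$.
\item[(iii)] If $0\neq\varphi\in H^1(G_S,\ad^0(1))$, then the event $\varphi(\gamma)\in(\gamma-1)\ad^0(1)$ has probability $\theta$ and is independent of $y(\gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to check the distributions over an Artinian quotient $A$. Let $L$ be the field cut out by $\rho_A\oplus\eta$. By Lemma~\ref{lem:image}, the group $\Gal(L/\Q)$ contains $\SL_2(A)$. The trace is smooth on residually non-scalar matrices of given determinant, which proves (i).

The central element $-1\in\SL_2(A)$ acts by $-1$ on $T_A$. There is also a central element acting on $\ad^0(1)$ by $a^2\neq1$, namely one for which $\rho_A$ is a suitable scalar $a\in\mu_{p-1}$. So the cohomology of $\Gal(L/\Q)$ vanishes with coefficients in $\ad^0(1)$, or in $T\otimes M$ for any $A$-module $M$.

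For (ii), let $c$ be a cocycle for the tautological class in $\Sel_m(X(m)_A)$. The group $c(G_L)$ is stable under the additive span ${\rm M}_2(A)$ of $\SL_2(A)$, so it equals $T\otimes M'$ for a submodule $M'\subset X(m)_A$. Modulo $M'$, the class of $c$ is inflated from $\Gal(L/\Q)$ and hence zero. Thus $M'=X(m)_A$, and $c(\gamma)$ is uniform even after conditioning on $\gamma|_L$. Take $\xi(\gamma)$ to be its coordinate along the eigenline of $\gamma$ with residual eigenvalue $1$.

For (iii), the group $\varphi(G_L)$ is nonzero, so it is all of $\ad^0(1)$ by irreducibility. The coinvariants of $\gamma$ on $\ad^0(1)$ have dimension one, and the claim follows.
\end{proof}

\begin{cor}\label{cor:transfer}
Let $(m,\cC)$ be a regular pair. Let $A$ be a quotient of $R(m)$ and $M$ a quotient of $X(m)_A$, both of length at most $\lambda^{19/20}$. Consider a function, bounded by $1$, which depends only on $y\in A$, on the submodule of $M/yM$ generated by $\xi$ (if $\cC$ is split), and on one event as in Lemma~\ref{lem:haar}{\rm(iii)}. Then its mean over $\ell\in\cC$ is its Haar mean plus $O(\cL^{-1})$.
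\end{cor}

\begin{proof}
It is a class function for a $p$-extension of $K_0$, Galois over $\Q$, of degree $\exp(O(\lambda^{19/20}))\leqslant D$. Apply Proposition~\ref{prop:cheb}.
\end{proof}

\section{Random level raising}\label{sec:random}

\subsection{Intersection multiplicities}\label{ss:mult}

For $R=R(m)$ and $F\in\m$, define
\[
\mu(F)=\min_{z\in\m}\len R/(F,z)\in\Z_{\geqslant1}\cup\{\infty\}.
\]
Suppose that $\mu(F)<\infty$. By Lemma~\ref{lem:ring}(ii), the ring $B=R/(F)$ is Cohen--Macaulay of dimension one. For a minimal prime $P$ of $B$, the function
\[
v_P(a)=\len(B_P)\cdot\len B/(P,a)
\]
is a positive multiple of the valuation on the normalization of $B/P$. The associativity formula for multiplicities reads
\begin{equation}\label{eq:assoc}
\len B/(a)=\sum_Pv_P(a).
\end{equation}
In particular $\sum_Pv_P(\m)\leqslant\mu(F)$, and there are at most $\mu(F)$ primes $P$.

Consider the powers of an element of $\m$ of least valuation. They show that the ideal $\{v_P\geqslant jv_P(\m)\}$ has colength at least $j$ in $R$, and that $\{v_P>jv_P(\m)\}$ has colength at least $j$ in $\m$. Hence for Haar distributed $y\in\m$,
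\begin{equation}\label{eq:tail}
\PP\bigl(v_P(y)>jv_P(\m)\bigr)\leqslant\theta^j.
\end{equation}
Likewise, let $\phi$ be a linear form on $R^h$ having a coefficient of valuation at most $w<\infty$, and let $\zeta\in R^h$ be Haar distributed. Conditioning on the other coordinates gives
\begin{equation}\label{eq:linear}
\PP\bigl(v_P(\phi(\zeta))\geqslant w+jv_P(\m)\bigr)\leqslant\theta^j.
\end{equation}

\subsection{The monodromy at a fixed prime}

Fix a prime $q\mid m$, and put
\[
d(m)=\dim_\F\m/(\m^2,p,\nu_q),\qquad\mu_q(m)=\mu(p\nu_q).
\]
Lemma~\ref{lem:ring}(i) gives $d(m\ell)\leqslant d(m)+1$, and also $d(m)\leqslant\omega(m)+O(1)$, where $\omega$ counts prime factors. If $d(m)=0$, then $R(m)$ is a quotient of $W(\F)[[\nu_q]]$. Taking $z=p+\nu_q$, we see that
\begin{equation}\label{eq:reset}
d(m)=0\quad\Longrightarrow\quad\mu_q(m)\leqslant2.
\end{equation}

\begin{lem}\label{lem:step1}
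Let $(m,\cC)$ be a regular pair and let $\ell$ be uniform in $\cC$. There is a function $G=G(\ell)\geqslant1$ such that:
\begin{enumerate}
\item[(i)] $\EE[G^{5/4}]\leqslant2$, and if $d(m)\geqslant1$ then $\EE[G^{5/4}4^{d(m\ell)-d(m)}]\leqslant9/10$.
\item[(ii)] If $\mu_q(m)\leqslant\lambda^{9/10}$, then outside an event of probability $O(\lambda^{-4})$,
\[
\mu_q(m\ell)\leqslant\len R(m)/(p\nu_q,y_\ell)\leqslant G\cdot\mu_q(m).
\]
\end{enumerate}
\end{lem}

\begin{proof}
If $\mu_q(m)>\lambda^{9/10}$, put $G=1$. Otherwise apply \S\ref{ss:mult} to $F=p\nu_q$, let $J=\lceil3\log\lambda\rceil$, and put
\[
G_P=\min\bigl(J+1,\lceil v_P(y_\ell)/v_P(\m)\rceil\bigr),\qquad
G=\frac{\sum_Pv_P(\m)G_P}{\sum_Pv_P(\m)}.
\]
These depend only on the image of $y_\ell$ in $R(m)/(F,\m^{J+1})$. This ring has length at most $(J+1)\mu_q(m)$, so Corollary~\ref{cor:transfer} applies. By \eqref{eq:tail}, all $G_P$ are at most $J$ outside an event of probability $O(\lambda\theta^J+\cL^{-1})=O(\lambda^{-4})$. Then (ii) follows from \eqref{eq:assoc} and Lemma~\ref{lem:ring}(i).

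In the Haar model, convexity and \eqref{eq:tail} give
\[
\alpha:=\EE[G^{5/4}-1]\leqslant\sum_{j\geqslant1}\bigl((j+1)^{5/4}-j^{5/4}\bigr)7^{-j}<\tfrac14,
\]
which proves the first half of (i).

Now let $d=d(m)\geqslant1$. The tangent space $\mathcal T$ of $R(m)/(p,\nu_q)$ is a Selmer group for $\ad^0$ with the zero condition at $q$. By the computation in Lemma~\ref{lem:ring}, its dual Selmer group also has dimension $d$. Fix a nonzero class $\varphi$ in the dual group, and an ideal $\mathfrak a\supset(\m^2,p,\nu_q)$ of colength one in $\m$. Let $\mathcal A$ be the event $y_\ell\in\mathfrak a$, and let $\mathcal B$ be the event that $\varphi$ vanishes at $\ell$.

The space $H^1(\Q_\ell,\ad^0)$ is the direct sum of the unramified line and the line imposed at level $m\ell$. By the Greenberg--Wiles formula, relaxing $\mathcal T$ at $\ell$ gives a space of dimension at most $d+1_{\mathcal B}$. Outside $\mathcal A$, this space contains a class with nonzero unramified localization, and that class is excluded at level $m\ell$. Hence
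\[
d(m\ell)-d\leqslant-1+1_{\mathcal A}+1_{\mathcal B}.
\]
In the Haar model, both events have probability $\theta$, and $\mathcal B$ is independent of $(G,\mathcal A)$. Moreover $\EE[G^{5/4}1_{\mathcal A}]\leqslant\theta+\alpha$. Therefore
\[
\EE\bigl[G^{5/4}4^{-1+1_{\mathcal A}+1_{\mathcal B}}\bigr]
\leqslant\tfrac14(1+3\theta)(1+3\theta+4\alpha)
\leqslant\tfrac14\cdot\tfrac{10}7\cdot\tfrac{17}7<0.87.
\]
Corollary~\ref{cor:transfer} transfers this bound to $\cC$ with an error $o(1)$.
\end{proof}

\subsection{The Selmer module}

Put
\[
b(m)=\dim_\F X(m)_\F,\qquad\mu_X(m)=\min\{\mu(pF):F\in\Fitt_1X(m)\}.
\]
By Lemma~\ref{lem:sel} we have $b(m\ell)\leqslant b(m)+1$, and $b(m\ell)=b(m)$ if $\ell$ is not split.

\begin{lem}\label{lem:step2}
Let $(m,\cC)$ be a regular pair with $\cC$ split, and let $\ell$ be uniform in $\cC$.
\begin{enumerate}
\item[(i)] If $b(m)\geqslant1$, then $\EE[4^{b(m\ell)-b(m)}]\leqslant4/5$.
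\item[(ii)] For each $M\geqslant1$ and $\epsilon>0$ there is $M^+=M^+(M,\epsilon)$ with the following property, for $x$ large in terms of $M$ and $\epsilon$. If $b(m)$ and $\mu_X(m)$ are at most $M$, then with probability at least $1-\epsilon$ we have $\mu_X(m\ell)\leqslant M^+$, and $X(m)_A/(\xi_\ell)$ has finite length, where $A=R(m)/(y_\ell)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), fix a surjection $X(m)\to\F$. By Corollary~\ref{cor:transfer}, the image of $\xi_\ell$ is nonzero with probability $1-\theta+o(1)$. In that case $b(m\ell)=b(m)-1$ by Lemma~\ref{lem:sel}(iii). It remains to note that $(1-\theta)/4+4\theta\leqslant11/14$.

For (ii), we may take $M$ to be an integer. Write $R=R(m)$ and $X=X(m)$, and choose $F\in\Fitt_1X$ with $\mu(pF)\leqslant M$. First let $(y,\xi)$ be Haar distributed, and let $j\geqslant1$. By \eqref{eq:assoc} and \eqref{eq:tail}, with probability at least $1-M\theta^j$ we have $\len R/(pF,y)\leqslant jM$. Fix such a $y$, and now let $v_P$ denote the valuations attached to $R/(y)$. There are at most $jM$ of them, and
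\[
\sum_Pv_P(\m)\leqslant\sum_Pv_P(pF)\leqslant jM.
\]

Present $X$ as a quotient of $R^h$, with basis $e_1,\dots,e_h$. By the definition of $\Fitt_1$, we can write $F=\sum_i\phi_i(e_i)$, where each $\phi_i$ is an $R$-linear combination of forms $\det(r_1,\dots,r_{h-1},\,\cdot\,)$ and the $r_a$ are relations. Realize $\xi$ as the image of a Haar distributed $\zeta\in R^h$. Take independent Haar distributed $c_i\in R$, and put
\[
F'=\sum_ic_i\phi_i(\zeta)\in\Fitt_0(X/(\xi)).
\]
For each $P$, some $\phi_i(e_i)$ has valuation at most $v_P(F)$. Two applications of \eqref{eq:linear} show that $v_P(F')\leqslant v_P(F)+2jv_P(\m)$ outside an event of probability $2\theta^j$. Put $M^+=(2j+1)jM$. Summing over $P$, we find that with probability at least $1-(2j+1)M\theta^j$,
\begin{equation}\label{eq:event}
\len R/(y,pF')\leqslant M^+\quad\text{for some }F'\in\Fitt_0(X/(\xi)).
\end{equation}
Choose $j$ so that this probability exceeds $1-\epsilon/2$.

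By Nakayama's lemma, \eqref{eq:event} depends only on $y$ modulo $\m^{M^++1}$ and on the span of $\xi$ modulo $(y,\m^{M^++1})$. The ideal $\m$ needs at most $M+2$ generators and $X$ needs at most $M$, so the relevant quotients have bounded length. By Corollary~\ref{cor:transfer}, the pair $(y_\ell,\xi_\ell)$ satisfies \eqref{eq:event} with probability at least $1-\epsilon$.

When it does, $F'$ kills $X_A/(\xi_\ell)$, which therefore has finite length. Moreover, by Lemma~\ref{lem:sel}(ii), the image of $F'$ in $A=R(m\ell)/(\nu_\ell)$ lifts to $\Fitt_1X(m\ell)$. Taking $z=\nu_\ell$ gives $\mu_X(m\ell)\leqslant M^+$.
\end{proof}

\section{Main results}\label{sec:main}

By Proposition~\ref{prop:crit}, Theorems~A and~B follow from the next statement, whose proof occupies this section.

\begin{thm}\label{thm:main}
All $n\in\cN$ outside a subset of relative density zero can be written as $n=m\ell$, with $\ell$ a split prime, so that conditions {\rm(a)} and {\rm(b)} of Proposition~\ref{prop:crit} hold.
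\end{thm}

\subsection{Reduction to boxes}

By \cite{Wi}, the number of $n\in\cN$ up to $x$ has order of magnitude $x\cL^{\delta-1}$. Trivial estimates show that $O(x/\cL)$ integers $n\leqslant x$ are not regular, or exceed $x(1-\cL^{-1})$, or have two prime factors in one interval. These are negligible.

For a set $\mathcal Q$ of admissible primes, let $\omega_{\mathcal Q}(n)$ count the prime factors of $n$ in $\mathcal Q$. The standard upper bound for multiplicative functions \cite[Thm.~01]{HT} gives, for $0<z<2$,
\[
\sum_{n\in\cN,\ n\leqslant x}z^{\omega_{\mathcal Q}(n)}
\ll x\cL^{\delta-1}\exp\Bigl((z-1)\sum_{\ell\in\mathcal Q,\ \ell\leqslant x}\ell^{-1}\Bigr).
\]
Take $z$ close to $1$ on either side. It follows that almost all $n\leqslant x$ in $\cN$ have $(1/50+o(1))\delta\lambda$ prime factors up to $Y_0$. Above $Y_0$, they have $(49/100+o(1))\delta\lambda$ split prime factors, and asymptotically as many non-split ones.

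Consequently, up to a negligible subset, $\cN\cap[1,x]$ is a disjoint union of \emph{boxes}
\[
\{n_0\ell_1\cdots\ell_r:\ell_i\in\cC_i\}\subset[1,x].
\]
Here $n_0$ is composed of primes up to $Y_0$, the cells $\cC_i$ lie in distinct intervals, $r\asymp\lambda$, $\omega(n_0)\leqslant r/40$, and at least $r/3$ cells are split. Number the cells so that the split ones come last.

Fix a box and choose $n$ uniformly in it. The $\ell_i$ are then independent and uniform in their cells. Let $\Omega$ be the event that $n$ is regular. Divisors of a regular integer are regular, so on $\Omega$ the lemmas of \S\ref{sec:random} apply each time a prime is added. It suffices to show that the probability that $\Omega$ holds while (a) or (b) fails for $\ell=\ell_r$ is $o(1)$, uniformly in the box.

\subsection{Condition (a)}

Let $q$ be a prime factor of $n_0$, or else fix an index $a<r$ and condition on the value $q=\ell_a$. Start from $m_0={\rm lcm}(n_0,q)$ and add the remaining primes in order. This gives levels $m_0,m_1,\dots,m_{r'}=n$, with $r'\in\{r-1,r\}$. Put $d_j=d(m_j)$. Let $G_j$ be the function of Lemma~\ref{lem:step1} for the step from $m_{j-1}$ to $m_j$, and let
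\[
\Lambda_j=\len R(m_{j-1})/(p\nu_q,y_{m_j/m_{j-1}})\geqslant\mu_q(m_j).
\]

\begin{lem}\label{lem:tight}
For $r/2\leqslant i\leqslant r'$ and $2\leqslant M\leqslant\lambda^{9/10}$, we have
\[
\PP(\Omega\text{ and }\Lambda_i>M)\ll M^{-5/4}.
\]
\end{lem}

\begin{proof}
Iterate Lemma~\ref{lem:step1}(i), stopping if a level is not regular. The probability that $\Omega$ holds and $d_j\geqslant1$ for all $j<i$ is at most
\[
4^{d_0}(9/10)^i\ll\bigl(4^{1/40}(9/10)^{1/2}\bigr)^r\leqslant0.99^r\ll M^{-5/4}.
\]
In the remaining case, let $\tau$ be the last $j<i$ with $d_j=0$. For each $t<i$, condition on $m_t$. The first bound of Lemma~\ref{lem:step1}(i) applies to the step after $t$, and the second to the later steps, giving
\[
\EE\Bigl[1_{\Omega,\ \tau=t}\prod_{t<j\leqslant i}G_j^{5/4}\Bigr]\leqslant8\,(9/10)^{i-t-1}.
\]
Sum over $t$ and use Markov's inequality. On $\Omega$, we obtain $\prod_{\tau<j\leqslant i}G_j\leqslant M/2$ outside an event of probability $O(M^{-5/4})$.

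The exceptional events of Lemma~\ref{lem:step1}(ii) have total probability $O(\lambda^{-3})$. Away from them, start from $\mu_q(m_\tau)\leqslant2$, which is \eqref{eq:reset}. By induction on $j$, we get $\Lambda_j\leqslant2G_{\tau+1}\cdots G_j\leqslant M$ for $\tau<j\leqslant i$.
\end{proof}

Take $i=r'$ and $M=\lambda^{9/10}$, and sum over the $O(\lambda)$ choices of $q$ or $a$. On $\Omega$, outside an event of probability $O(\lambda^{-1/8})$, the ring $R(n/\ell_r)/(y_{\ell_r},p\nu_q)$ has finite length for every prime $q\mid n/\ell_r$. This is condition (a).

\subsection{Condition (b)}

Put $n_i=n_0\ell_1\cdots\ell_i$, and fix $\epsilon>0$. All events below are intersected with $\Omega$.

When the first split cell is reached, we have $b(n_i)\leqslant r/40+O(1)$. By Lemma~\ref{lem:step2}(i), the probability that $b(n_i)$ stays positive from then until $i=r-1$ is
\[
\ll\bigl(4^{1/40}(4/5)^{1/3}\bigr)^r=o(1).
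\]
The same lemma shows that the probability that its last zero in this range occurs at a given time $t$ is $O((4/5)^{r-t})$. So there is $H=H(\epsilon)$ such that, outside an event of probability $\epsilon$, we have $b(n_t)=0$ for some $t\in[r-H,r-1]$.

Next apply Lemma~\ref{lem:tight} with $q=\ell_1$. It gives $M=M(\epsilon)\geqslant H$ such that, outside a further event of probability $\epsilon$, we have $\mu_q(n_t)\leqslant M$ for all $t\in[r-H,r-1]$. If $b(n_t)=0$, then $\Fitt_1X(n_t)$ is the unit ideal, so
\[
\mu_X(n_t)\leqslant\mu(p)\leqslant\mu_q(n_t)\leqslant M,
\]
and $b(n_i)\leqslant H$ for all $i\geqslant t$.

For each of the $H$ possible values of $t$, apply Lemma~\ref{lem:step2}(ii) to the steps from $n_t$ to $n_r$. Each time use the bound produced by the previous step, with error probability $\epsilon/H^2$. There are at most $H$ steps, so all these bounds depend only on $\epsilon$. The last application gives condition (b). Thus (b) fails with probability at most $3\epsilon$ once $x$ is large. This proves Theorem~\ref{thm:main}, and with it Theorems~A and~B. \qed

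\begin{thebibliography}{KMR}
\bibitem[AH]{AH} A.~Agboola and B.~Howard, \emph{Anticyclotomic Iwasawa theory of CM elliptic curves}, with an appendix by K.~Rubin, Ann. Inst. Fourier \textbf{56} (2006).
\bibitem[BD]{BD} M.~Bertolini and H.~Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. \textbf{162} (2005).
\bibitem[B\"o]{Bo} G.~B\"ockle, \emph{Presentations of universal deformation rings}, in $L$-functions and Galois representations, LMS Lecture Note Ser. \textbf{320} (2007).
\bibitem[BuD]{BuD} A.~Burungale and D.~Disegni, \emph{On the non-vanishing of $p$-adic heights on CM abelian varieties, and the arithmetic of Katz $p$-adic $L$-functions}, arXiv:1803.09268.
\bibitem[CW]{CW} F.~Castella and X.~Wan, \emph{The Iwasawa main conjectures for ${\rm GL}_2$ and derivatives of $p$-adic $L$-functions}, arXiv:2001.03878.
\bibitem[DT]{DT} F.~Diamond and R.~Taylor, \emph{Non-optimal levels of mod $l$ modular representations}, Invent. Math. \textbf{115} (1994).
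\bibitem[Do]{Do} K.~Dorobisz, \emph{The inverse problem for universal deformation rings and the special linear group}, Trans. Amer. Math. Soc. \textbf{368} (2016); arXiv:1308.1346.
\bibitem[EPW]{EPW} M.~Emerton, R.~Pollack and T.~Weston, \emph{Variation of Iwasawa invariants in Hida families}, Invent. Math. \textbf{163} (2006).
\bibitem[Gr]{Gr} R.~Greenberg, \emph{Elliptic curves and $p$-adic deformations}, CRM Proc. Lecture Notes \textbf{4} (1994).
\bibitem[HT]{HT} R.~Hall and G.~Tenenbaum, \emph{Divisors}, Cambridge Univ. Press, 1988.
\bibitem[Ho1]{Ho1} B.~Howard, \emph{Bipartite Euler systems}, J. reine angew. Math. \textbf{597} (2006).
\bibitem[Ho2]{Ho2} B.~Howard, \emph{Central derivatives of $L$-functions in Hida families}, Math. Ann. \textbf{339} (2007).
\bibitem[KMR]{KMR} Z.~Klagsbrun, B.~Mazur and K.~Rubin, \emph{A Markov model for Selmer ranks in families of twists}, Compos. Math. \textbf{150} (2014).
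\bibitem[KM]{KM} J.~Kramer-Miller, \emph{$p$-adic $L$-functions on Hida families}, arXiv:1507.01814.
\bibitem[LO]{LO} J.~Lagarias and A.~Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic number fields, Academic Press, 1977.
\bibitem[LS]{LS} R.~Lemke Oliver and A.~Smith, \emph{Faithful Artin induction and the Chebotarev density theorem}, arXiv:2405.08383.
\bibitem[MTT]{MTT} B.~Mazur, J.~Tate and J.~Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. \textbf{84} (1986).
\bibitem[Mo]{Mo} H.~Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. \textbf{227}, 1971.
\bibitem[Ne]{Ne} J.~Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).
\bibitem[PTW]{PTW} L.~Pierce, C.~Turnage-Butterbaugh and M.~M.~Wood, \emph{An effective Chebotarev density theorem for families of number fields, with an application to $\ell$-torsion in class groups}, arXiv:1709.09637.
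\bibitem[PS]{PS} R.~Pollack and V.~Serban, \emph{Non-vanishing of critical $L$-values in Hida families}, arXiv:2208.02769.
\bibitem[Po]{Po} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. \textbf{160} (2004).
\bibitem[Ra]{Ra} R.~Ramakrishna, \emph{Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. \textbf{156} (2002).
\bibitem[SU]{SU} C.~Skinner and E.~Urban, \emph{The Iwasawa main conjectures for ${\rm GL}_2$}, Invent. Math. \textbf{195} (2014).
\bibitem[Sm]{Sm} A.~Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.
\bibitem[St]{St} H.~Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. \textbf{23} (1974).
\bibitem[TZ]{TZ} J.~Thorner and A.~Zaman, \emph{A zero density estimate for Dedekind zeta functions}, arXiv:1909.01338.
\bibitem[Vi]{Vi} S.~Vigni, \emph{Analytic rank one propagation in Hida families}, arXiv:2608.13145.
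\bibitem[Wi]{Wi} E.~Wirsing, \emph{Das asymptotische Verhalten von Summen \"uber multiplikative Funktionen}, Math. Ann. \textbf{143} (1961).
\bibitem[Zh]{Zh} W.~Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. \textbf{2} (2014).
\end{thebibliography}
\end{document}
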